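\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\setlist[enumerate,1]{label={(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cG}{\mathcal G}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Temperedness and the uniqueness threshold]{Temperedness and the uniqueness threshold for percolation in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a growth indicator function $\psi_p$ to Bernoulli percolation on Bruhat--Tits buildings of dimension at least two and on products of regular trees. We prove that $\psi_p\le\rho$ up to and including the uniqueness threshold $p_u$, while $\psi_p=2\rho$ above it. It follows that $p_u$ equals the $\ell^2$-boundedness threshold $p_{2\to2}$ on all these graphs. For irreducible buildings and for powers of a tree we also find the exact exponential decay rate of the connection probability at $p_u$, in every direction.
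\end{abstract}

\maketitle

\section{Introduction}

Take a connected, locally finite, quasi-transitive graph $\cG$ with vertex set $V$, and keep each edge independently with probability $p$. Write $x\lr y$ if $x$ and $y$ lie in the same cluster, and put $\tau_p(x,y)=\PP_p(x\lr y)$. On a nonamenable graph there are three natural measures of the size of the infinite clusters:
\begin{enumerate}
\item Their number, which is one above the \emph{uniqueness threshold} $p_u$.
\item Their exponential growth rate, compared with that of $\cG$.
\item The norm on $\ell^2(V)$ of the matrix $T_p=(\tau_p(x,y))$, which is finite below the \emph{$\ell^2$-boundedness threshold} $p_{2\to2}=\sup\{p:\|T_p\|<\infty\}$.
\end{enumerate}
The threshold $p_{2\to2}$ was introduced by Hutchcroft \cite{Hut19,Hut20b}. One always has $p_{2\to2}\le p_u$, and the problem is to decide when equality holds. On the $d$-regular tree $\T_d$ it fails, since $p_{2\to2}=(d-1)^{-1/2}$ and $p_u=1$. Hutchcroft and Pan \cite{HP24} found the first nonamenable graphs with $p_{2\to2}=p_u$, among them $\T_d\times\Z^k$. Their examples all have an infinite amenable factor or normal subgroup. To our knowledge the problem has remained open for the product of two trees, and for every building of higher rank.

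We solve it for these graphs, and we relate (i), (ii) and (iii) exactly. Our guide is the work of Lutsko, Weich and Wolf \cite{LWW} on discrete subgroups of Lie groups, with a cluster in the role of an orbit.

We first describe the setting. Let $G=G_1\times\dots\times G_\ell$, where each factor is either
\begin{itemize}
\item the group of rational points of a connected, almost simple, isotropic algebraic group over a non-archimedean local field, or
\item the automorphism group of $\T_d$ for some $d\ge3$, which we count as having rank one.
\end{itemize}
The rank $r$ of $G$ is the sum of the ranks of the factors. Let $\cG$ be any connected locally finite graph on which $G$ acts with compact open vertex stabilizers and finitely many orbits. Fix a vertex $o$. The main examples are Cartesian products of regular trees and $1$-skeleta of Bruhat--Tits buildings.

Let $K$ be a special maximal compact subgroup, and let $\mu\colon G\to\fa_+$ be the Cartan projection to the closed Weyl chamber of $\fa\cong\R^r$. Let $\rho$ be the linear form with $\vol(KgK)\asymp e^{2\rho(\mu(g))}$. For a product of trees, $\mu$ lists the distances in the factors, and $2\rho(j_1,\dots,j_r)=\sum j_i\log(d_i-1)$. For $\lambda$ in the translation lattice $\Lambda\subset\fa$, let $a_\lambda\in G$ be the corresponding translation. In analogy with Quint \cite{Qui02}, we define the \emph{growth indicator function} of the percolation by
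\[
\psi_p(\lambda)=\lim_{j\to\infty}\frac1j\log\EE_p\,\#\{x\in Ka_{j\lambda}o: x\lr o\},\qquad\lambda\in\Lambda\cap\fa_+ .
\]
It extends to a continuous homogeneous function on $\fa_+$, and $\psi_p\le2\rho$.

\begin{theorem}\label{thm:main}
Suppose that $r\ge2$. Then $0<p_{2\to2}=p_u<1$. Moreover,
\[
\psi_p\le\rho\quad\text{for }0<p\le p_u,\qquad\qquad\psi_p=2\rho\quad\text{for }p_u<p\le1 .
\]
\end{theorem}

So the expected growth of a cluster is either at most the square root of the volume growth, or equal to it in the exponential scale. On a single tree all intermediate rates occur, so the rank assumption is needed.

The function $g\mapsto\tau_p(o,go)$ is positive definite, because $\tau_p(x,y)=\EE_p\sum_C1_C(x)1_C(y)$, with $C$ running over the clusters. Let $\pi_p$ be the cyclic unitary representation of $G$ that it defines. This is our substitute for $L^2(\Gamma\backslash G)$.

\begin{corollary}\label{cor:equiv}
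For $r\ge2$ and $0<p\le1$ the following are equivalent:
\begin{enumerate}
\item $p\le p_u$.
\item Almost surely the number of infinite clusters is not one.
\item $\psi_p\le\rho$.
\item There is $C>0$ with $\tau_p(o,go)\le Ce^{-\rho(\mu(g))}$ for all $g\in G$.
\item $\pi_p$ is tempered.
\end{enumerate}
\end{corollary}

In particular, connection probabilities decay exponentially throughout the nonuniqueness phase, including at its endpoint. There the bound (iv) is sharp. Write $\fa=\fa_1\oplus\dots\oplus\fa_\ell$ according to the factors of $G$.

\begin{theorem}\label{thm:critical}
Suppose that $r\ge2$. Then $\psi_{p_u}=\rho$ on $\fa_+\cap\fa_i$ for at least one $i$. If $\ell=1$, or if $\cG$ is the Cartesian power $\T_d^r$, then $\psi_{p_u}=\rho$ on all of $\fa_+$, and
\[
\tau_{p_u}(o,go)=e^{-(1+o(1))\rho(\mu(g))}\qquad\text{as }g\to\infty .
\]
\end{theorem}

For example, on $\T_d\times\T_d$ we obtain
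\[
\tau_{p_u}(x,y)=(d-1)^{-(\frac12+o(1))\dist(x,y)},
\]
although the value of $p_u$ is unknown. For products of unequal factors we do not know whether $\psi_{p_u}=\rho$ on the whole chamber.

\subsection{Related results}

Grimmett and Newman \cite{GN90} discovered the nonuniqueness phase on $\T_d\times\Z$, and Benjamini and Schramm \cite{BS96} began its general study. Hutchcroft \cite{Hut20a,Hut20b} proved $p_c<p_{2\to2}$ on graphs with a quasi-transitive nonunimodular group of automorphisms, a class that contains ours. Failure of uniqueness at $p_u$ was shown by Schonmann \cite{Sch99b} for $\T_d\times\Z$, by Peres \cite{Per00} for nonamenable products, and by Lyons and Schramm \cite{LS99} for Kazhdan groups. Thus the equivalence of (i) and (ii) in Corollary~\ref{cor:equiv} is known in the main examples. Those results do not give the rate in (iv).

The closest earlier work is \cite{HP24}. Besides $p_{2\to2}=p_u$, it shows that on $\T_d\times\Z^k$ the dimension of the limit set of a cluster in $\partial\T_d$ jumps at $p_u$ from at most one half to one. The exponent one half goes back to work such as that of Lalley and Sellke \cite{LS97} on branching Brownian motion.

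Lutsko, Weich and Wolf \cite{LWW} prove that $L^2(\Gamma\backslash G)$ is tempered exactly when $\psi_\Gamma\le\rho$. We take three ideas from them. First, a matrix coefficient is $e^{-2\rho}$ times a counting function. Second, the underlying estimate is the volume of the intersection of a compact piece of a horospherical group with its conjugates. Third, in higher rank the deviation of $\psi$ from $\rho$ is governed by a Weyl-invariant convex object, so it cannot stay confined to a few directions. They deduce, outside type $A_2$, that a non-tempered subgroup has a limit cone meeting the walls.

We do not apply their theorems, which concern subgroups. In place of their spectral argument we use independence, through a second moment estimate of the kind familiar on trees \cite{Lyo90}. The conclusion is then stronger: growth above $\rho$ forces growth $2\rho$. For discrete subgroups that statement is false \cite{FO}.

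The device of joining two clusters that run side by side comes from \cite{GN90,Per00}. In higher rank, unbounded contact between neighbouring sets also drives the work of Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} and of Greb\'ik and Recke \cite{GR} on Poisson--Voronoi tessellations. The new point here is the choice of the displacement between the two clusters. We take it to be orthogonal to their direction of travel with respect to the polyhedral norm defined by $\rho$. This keeps the second moment bounded however far apart they are.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects the facts that we use about $G$ and about percolation. Section~\ref{sec:decay} shows that the bound $\psi_p\le\rho$ controls $T_p$ and $\pi_p$. The main step is Theorem~\ref{thm:chains} in Section~\ref{sec:lro}, from which we derive Theorem~\ref{thm:main} and Corollary~\ref{cor:equiv}. In Section~\ref{sec:critical} the same estimate gives a convexity property of $\rho-\psi_p$, and with it Theorem~\ref{thm:critical}. Section~\ref{sec:examples} treats products of trees, the building of $\mathrm{PGL}_3$, and continuum percolation on symmetric spaces.

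\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}\label{ss:notation}
We describe the data for one factor. For $G$ we take products.

Suppose that the factor is algebraic, over a field with uniformizer $\varpi$ and residue field of order $q$. Let $\Lambda$ be the cocharacter lattice of a maximal split torus, and put $a_\lambda=\lambda(\varpi)$. Let $N$ be the unipotent group attached to the positive roots. We multiply each indivisible positive root $\alpha$ by $(\dim\mathfrak g_\alpha+2\dim\mathfrak g_{2\alpha})\log q$, and call the resulting set of linear forms $\Sigma^+$. Let $U\subset N$ be the product of the root subgroups of level zero in the Bruhat--Tits filtration.

For $\operatorname{Aut}(\T_d)$, let $\Lambda=\Z$ and $a_j=a^j$, where $a$ is a translation of length one. Let $K$ be the stabilizer of a vertex on its axis. Let $N$ consist of the automorphisms that fix pointwise some ray to the repelling end of $a$, and put $U=N\cap K$. The only element of $\Sigma^+$ is $j\mapsto j\log(d-1)$.

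In both cases $2\rho=\sum_{\alpha\in\Sigma^+}\alpha$, and each $\alpha$ is proportional to a form that is integral on $\Lambda$. The Weyl group $W$ preserves $\Lambda$ and acts irreducibly on each $\fa_i$. The only norm that we use on $\fa=\Lambda\otimes\R$ is the polyhedral norm
\[
\|v\|=\frac12\sum_{\alpha\in\Sigma^+}|\alpha(v)| .
\]
It is $W$-invariant and equals $\rho$ on $\fa_+$. Put $U_\lambda=a_\lambda Ua_{-\lambda}$, and normalize the Haar measure of $N$ by $\vol(U)=1$. The following facts are standard; see \cite{BT72,Mac71,FN91}.

\begin{enumerate}[label=(G\arabic*)]
\item There is a compact set $\mathcal C$ such that the sets $\mathcal Ca_\lambda\mathcal C$, for $\lambda\in\Lambda\cap\fa_+$, cover $G$. On such a set $\mu=\lambda+O(1)$, and its volume is $\asymp e^{2\rho(\lambda)}$. Also $a_{\sigma\lambda}\in Ka_\lambda K$ for $\sigma\in W$.
\item The elements $a_\lambda$ normalize $N$, and the map $N\times\Lambda\to G$, $(n,\lambda)\mapsto na_\lambda$, is proper.
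\item The set $U$ is compact, and every compact subset of $N$ lies in some $U_\lambda$. For finite nonempty $\Omega\subset\Lambda$,
\[
\vol\Big(\bigcap_{\lambda\in\Omega}U_\lambda\Big)=\exp\Big(-\sum_{\alpha\in\Sigma^+}\max_{\lambda\in\Omega}\alpha(\lambda)\Big).
\]
\end{enumerate}
The last formula holds because $N$, with its measure, is the product of its root groups. In each root group the conjugates of the level zero subgroup are nested and have measure $e^{-\alpha(\lambda)}$.

\subsection{Percolation}
We use Harris' inequality, which says that increasing events are positively correlated. In particular $\tau_p(x,z)\ge\tau_p(x,y)\tau_p(y,z)$. We also need three known results, valid on every quasi-transitive graph.

First, for $p>p_u$ there is almost surely exactly one infinite cluster \cite{HP99,Sch99a}, and by \cite{LS99,Tan19}
\begin{equation}\label{eq:pu}
p_u=\inf\{p:\inf_{x,y}\tau_p(x,y)>0\}.
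\end{equation}
Second, by \cite[Theorem 2.38]{Gri99} and approximation by events depending on finitely many edges,
\begin{equation}\label{eq:power}
\tau_{p^\gamma}(x,y)\le\tau_p(x,y)^\gamma\qquad\text{for }\gamma\ge1 .
\end{equation}
Third, let $\mathsf A$ be the adjacency matrix and $p<p'$. Then $T_{p'}\le\sum_{j\ge0}\big(\frac{p'-p}{1-p}T_p\mathsf A\big)^jT_p$ entrywise \cite[Section 2]{Hut19}. Hence
\begin{equation}\label{eq:open}
\|T_p\|<\infty\quad\Longrightarrow\quad p<p_{2\to2}.
\end{equation}

\subsection{The growth indicator function}
Fix $p\in(0,1]$. Write $o_\lambda=a_\lambda o$ and $\tau_p(\lambda)=\tau_p(o,o_\lambda)$. A compact set $C\subset G$ moves $o$ to finitely many vertices, so Harris' inequality gives
\begin{equation}\label{eq:compare}
\tau_p(o,cgc'o)\asymp\tau_p(o,go)\qquad(g\in G,\ c,c'\in C).
\end{equation}

\begin{lemma}\label{lem:rate}
The limit $m_p(\lambda)=\lim_{j\to\infty}-\frac1j\log\tau_p(j\lambda)$ exists for $\lambda\in\Lambda$ and extends to a $W$-invariant seminorm on $\fa$. We have
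\[
\tau_p(\lambda)\le e^{-m_p(\lambda)},\qquad\tau_p(\lambda)=e^{-m_p(\lambda)+o(\|\lambda\|)},
\]
and $\psi_p=2\rho-m_p$ on $\fa_+$.
\end{lemma}

\begin{proof}
The function $-\log\tau_p$ on $\Lambda$ is even, nonnegative and subadditive. By Fekete's lemma the limit exists and is at most $-\log\tau_p(\lambda)$. It is homogeneous and subadditive, so it extends to a seminorm. It is $W$-invariant by (G1) and \eqref{eq:compare}.

Given $\varepsilon>0$, there is a finite set $S\subset\Lambda$ such that every large $\lambda$ can be written as $j\lambda_1+\lambda_2$, with $\lambda_1\in S$, $j\ge1$ and $\|\lambda_2\|\le\varepsilon\|\lambda\|$. Subadditivity gives $-\log\tau_p(\lambda_2)=O(\|\lambda_2\|)$, and the asymptotic formula follows.

Finally, for dominant $\lambda$ the set $Ka_\lambda o$ has $\asymp e^{2\rho(\lambda)}$ elements. By \eqref{eq:compare}, each is connected to $o$ with probability $\asymp\tau_p(\lambda)$.
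\end{proof}

Thus $\psi_p\le\rho$ means that $m_p\ge\|\cdot\|$ on $\fa$.

\subsection{Temperedness}
A unitary representation is \emph{tempered} if it is weakly contained in the regular representation. This holds if it has a cyclic vector whose diagonal coefficient lies in $L^{2+\varepsilon}(G)$ for all $\varepsilon>0$ \cite[Theorem 1]{CHH88}.

Convolution by $1_{KgK}$ has norm $\vol(KgK)\,\Xi(g)$ on $L^2(G)$, where $\Xi$ is the Harish-Chandra function. This function is at most a polynomial in $\mu(g)$ times $e^{-\rho(\mu(g))}$; see \cite{Mac71,FN91} and \cite[Lemme II.1.1]{Wal03}. Therefore, for some constants $C$ and $D$,
\begin{equation}\label{eq:herz}
\|1_{\mathcal Ca_\lambda\mathcal C}\|_{L^2(G)\to L^2(G)}\le C(1+\|\lambda\|)^De^{\|\lambda\|}.
\end{equation}

\section{Decay of connectivity and the $\ell^2$ threshold}\label{sec:decay}

The results of this section hold in any rank, and the arguments are standard.

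\begin{proposition}\label{prop:decay}
Let $0<p\le1$.
\begin{enumerate}
\item If $m_p(v)>\|v\|$ for all $v\ne0$, then $T_p$ is bounded.
\item If $\psi_p\le\rho$, then $\tau_p(o,go)\le Ce^{-\rho(\mu(g))}$, the representation $\pi_p$ is tempered, and $p\le p_{2\to2}$.
\item If $\inf_{x,y}\tau_p(x,y)>0$, then $T_p$ is unbounded and $\pi_p$ is not tempered.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By compactness, $m_p\ge(1+\eta)\|\cdot\|$ for some $\eta>0$. By Lemma~\ref{lem:rate} and \eqref{eq:compare}, the function $g\mapsto\tau_p(o,go)$ is at most a constant times
\[
\Phi=\sum_{\lambda\in\Lambda\cap\fa_+}e^{-(1+\eta)\|\lambda\|}\,1_{\mathcal Ca_\lambda\mathcal C}.
\]
Convolution by $\Phi$ is bounded on $L^2(G)$, by \eqref{eq:herz}. Let $x_1,\dots,x_k$ represent the $G$-orbits in $V$. Each $\ell^2(Gx_i)$ embeds in $L^2(G)$, and Harris' inequality gives $\tau_p(gx_i,g'x_j)\le C\Phi(g^{-1}g')$. So each of the finitely many blocks of $T_p$ is bounded.

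(ii) The pointwise bound follows from Lemma~\ref{lem:rate}, (G1) and \eqref{eq:compare}. By (G1) it puts the coefficient in $L^{2+\varepsilon}(G)$, so $\pi_p$ is tempered. Note that $p<1$, since $m_1=0$. Any $p'\in(0,p)$ is $p^\gamma$ for some $\gamma>1$. Then \eqref{eq:power} gives $m_{p'}\ge\gamma\|\cdot\|$, and $T_{p'}$ is bounded by (i).

(iii) The columns of $T_p$ are not square summable. Let $f_g$ be the uniform probability density on $KgK$. Then $\|\pi_p(f_g)\|\ge\inf\tau_p>0$, whereas $f_g$ has norm $\Xi(g)\to0$ in the regular representation.
\end{proof}

\section{Long-range order and the growth indicator function}\label{sec:lro}

We now prove the converse direction. We drop the index $p$ where it is fixed.

\begin{proposition}\label{prop:lro}
Let $r\ge2$ and $0<p\le1$. If $\psi_p(v)>\rho(v)$ for some $v\in\fa_+$, then $\inf_{x,y}\tau_p(x,y)>0$.
\end{proposition}

It rests on the following lower bound for $\tau(u)$. We start one open chain at $o$ and another at $o_u$, and we let $N$ move the two chains together. Call a finite sequence \emph{unimodal} if it is first nondecreasing and then nonincreasing, where either part may be empty.

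\begin{theorem}\label{thm:chains}
Let $v,v'\in\Lambda\setminus\{0\}$ and $\beta,\beta'>0$ satisfy $\tau(v)>e^{-\beta}$ and $\tau(v')>e^{-\beta'}$. Then there are $c,L>0$ with the following property. Let $u\in\Lambda$ and $t\ge1$, and put $x_s=sv$ and $y_s=u+sv'$. Assume that for all integers $0\le s,s'\le t$:
\begin{enumerate}[label=(\alph*)]
\item $\|x_s-y_{s'}\|>L$;
\item the sequence $0,\ \alpha(x_s),\ \alpha(y_{s'}),\ \alpha(u)$ is unimodal for every $\alpha\in\Sigma^+$.
\end{enumerate}
Let $H$ be the event that $o_{x_s}\lr o_{y_{s'}}$ for some $0\le s,s'\le t$. Then $\tau(u)\ge c\,\PP(H)^2/S$, where
\[
S=\sum_{s,s'=0}^t\exp\Big((\beta-\|v\|)s+(\beta'-\|v'\|)s'+\|u\|-\|x_s-y_{s'}\|\Big).
\]
\end{theorem}

The constants $c$ and $L$ do not depend on $u$ or $t$.

\begin{proof}[Proof of Proposition~\ref{prop:lro} from Theorem~\ref{thm:chains}]
By hypothesis, the $W$-invariant open cone $O=\{v\in\fa:m(v)<\|v\|\}$ is nonempty. Put
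\[
\Lambda_0=\{u\in\Lambda:\inf_{j\ge1}\tau(ju)>0\}.
\]
By Harris' inequality, $\Lambda_0$ is a subgroup, and it contains $u$ whenever it contains a positive multiple of $u$. It is $W$-invariant by (G1) and \eqref{eq:compare}. Let $\mathfrak d$ be its real span. Then $m$ vanishes on $\mathfrak d$. We claim that
\begin{equation}\label{eq:claim}
\mathfrak d+\R v=\fa\qquad\text{for every }v\in O\cap\Lambda .
\end{equation}

By $W$-invariance we may assume that $v$ is dominant. After replacing $v$ by a multiple, we have $\tau(v)>e^{-\beta}$ for some $0<\beta<\|v\|$. Let $u_0\in\Lambda\setminus\R v$. The function $\xi\mapsto\|u_0+\xi v\|$ is convex, piecewise linear and proper, so it attains its minimum at a break point. Break points have the form $-\alpha(u_0)/\alpha(v)$ and are rational. Clearing denominators, we find a nonzero $u_1\in\Lambda\cap(\mathbb Q_{>0}u_0+\mathbb Qv)$ with
\begin{equation}\label{eq:orth}
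\|u_1+\xi v\|\ge\|u_1\|\qquad\text{for all }\xi\in\R .
\end{equation}

Apply Theorem~\ref{thm:chains} with $v'=v$, $\beta'=\beta$ and $u=ju_1$, where $j\|u_1\|>L$. By \eqref{eq:orth},
\[
\|x_s-y_{s'}\|=\|u+(s'-s)v\|\ge\|u\|>L .
\]
This gives (a), and it also gives $S\le(1-e^{\beta-\|v\|})^{-2}$ for all $j$ and $t$. Condition (b) holds because $\alpha(x_s)\ge0$ and $\alpha(y_{s'})\ge\alpha(u)$.

Fix a path from $o$ to $o_u$. Its translate by $a_{sv}$ joins $o_{x_s}$ to $o_{y_s}$. Infinitely many of these translates are pairwise disjoint, and each is open with the same positive probability. Hence $\PP(H)\to1$ as $t\to\infty$, and
\[
\tau(ju_1)\ge c\,(1-e^{\beta-\|v\|})^2\qquad\text{for all large }j .
\]
So $u_1\in\Lambda_0$ and $u_0\in\mathfrak d+\R v$. This proves \eqref{eq:claim}.

The set $O\cap\Lambda$ is nonempty and $r\ge2$, so \eqref{eq:claim} shows that $\Lambda_0\ne0$. Any nonzero $v\in\Lambda_0$ has $m(v)=0$ and therefore lies in $O$. Applying \eqref{eq:claim} to this $v$ gives $\mathfrak d=\fa$. Hence $\Lambda_0=\Lambda$. For a basis $e_1,\dots,e_r$ of $\Lambda$ we conclude that
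\[
\tau(\lambda)\ge\prod_{i=1}^r\inf_{j\ge1}\tau(je_i)>0\qquad\text{for all }\lambda\in\Lambda .
\]
The proposition follows from (G1), \eqref{eq:compare} and the finiteness of the number of orbits.
\end{proof}

For the proof of Theorem~\ref{thm:chains} we need one volume computation.

\begin{lemma}\label{lem:volume}
Let $x,y,u\in\Lambda$, and suppose that $0,\alpha(x),\alpha(y),\alpha(u)$ is unimodal for every $\alpha\in\Sigma^+$. Then
\[
\frac{\vol(U_0\cap U_x\cap U_y\cap U_u)}{\vol(U_0\cap U_u)}=\exp\big(\|u\|-\|x\|-\|y-x\|-\|u-y\|\big).
\]
\end{lemma}

\begin{proof}
Let $M_\alpha$ be the largest of the four values of $\alpha$. By unimodality,
\[
|\alpha(x)|+|\alpha(y-x)|+|\alpha(u-y)|=2M_\alpha-\alpha(u).
\]
Subtracting $|\alpha(u)|$ and dividing by two turns the right side into $M_\alpha-\max(0,\alpha(u))$. Now sum over $\alpha$ and use (G3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chains}]
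\emph{The chains.} Choose a finite set $F$ of edges so large that the events
\[
E=\{o\lr o_v\text{ within }F\},\qquad E'=\{o\lr o_{v'}\text{ within }F\}
\]
have probabilities at least $e^{-\beta}$ and $e^{-\beta'}$. For $n\in N$, define
\[
E_n=\bigcap_{i=0}^{t-1}na_{x_i}E,\qquad E'_n=\bigcap_{i=0}^{t-1}na_{y_i}E' .
\]
On $E_n$ the vertices $no_{x_0},\dots,no_{x_t}$ lie in one cluster. On $E_n'$ the same is true of $no_{y_0},\dots,no_{y_t}$.

By invariance, any $j$ consecutive events in the first intersection hold together with a probability $b_j$ that depends only on $j$. Define $b_j'$ in the same way, and put $b_0=b_0'=1$. Harris' inequality gives
\begin{equation}\label{eq:tail}
b_{t-s}\le e^{\beta s}b_t,\qquad b'_{t-s}\le e^{\beta's}b'_t\qquad(0\le s\le t).
\end{equation}

\emph{Overlaps.} The set $\{g\in G:gF\cap F\ne\emptyset\}$ is compact. By (G2), there are $L>0$ and a compact set $D\subset N$ such that every element $na_\lambda$ of this set has $n\in D$ and $\|\lambda\|\le L$. Since
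\[
(n'a_\lambda)^{-1}na_{\lambda'}=(a_{-\lambda}n'^{-1}na_\lambda)\,a_{\lambda'-\lambda},
\]
we obtain
\begin{equation}\label{eq:overlap}
n'a_\lambda F\cap na_{\lambda'}F\ne\emptyset\quad\Longrightarrow\quad\|\lambda-\lambda'\|\le L\ \text{ and }\ n'^{-1}n\in a_\lambda Da_{-\lambda}.
\end{equation}
This is the constant $L$ of the theorem. By (a), the edges used by any $E_n$ are disjoint from the edges used by any $E'_{n'}$.

\emph{First moment.} Let $\nu$ be the normalized restriction of Haar measure to $U_0\cap U_u$, and put
\[
Z=\int 1_{E_n\cap E'_n\cap nH}\,d\nu(n).
\]
All three events are increasing, so
\begin{equation}\label{eq:first}
\EE Z\ge b_tb'_t\,\PP(H).
\end{equation}

\emph{Second moment.} Let $n,n'\in U_0\cap U_u$. Let $s=s(n,n')$ be the least integer in $[0,t]$ such that all the sets $n'a_{x_i}F$ with $s\le i<t$ are disjoint from $\bigcup_{i<t}na_{x_i}F$. Define $s'=s'(n,n')$ in the same way for the second chain.

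Discard the first $s$ steps of $E_{n'}$ and the first $s'$ steps of $E'_{n'}$. What remains of these two events, together with $E_n$ and $E'_n$, gives four events that depend on pairwise disjoint sets of edges. By \eqref{eq:tail},
\begin{equation}\label{eq:pair}
\PP(E_n\cap E'_n\cap E_{n'}\cap E'_{n'})\le b_t\,b'_t\,b_{t-s}\,b'_{t-s'}\le(b_tb'_t)^2e^{\beta s+\beta's'}.
\end{equation}

By (G3) we can choose $\lambda_0\in\Lambda$, independently of $u$ and $t$, with
\[
U_{\lambda_0}\supset U^{-1}U\ \cup\ a_{-v}Da_v\ \cup\ a_{-v'}Da_{v'} .
\]
Then $n'^{-1}n\in U_{\lambda_0}\cap U_{u+\lambda_0}$. If $s\ge1$, the set $n'a_{x_{s-1}}F$ meets some $na_{x_i}F$, so \eqref{eq:overlap} gives $n'^{-1}n\in U_{x_s+\lambda_0}$. This also holds for $s=0$, since $x_0=0$. In the same way $n'^{-1}n\in U_{y_{s'}+\lambda_0}$. Therefore
\[
n\in n'\,a_{\lambda_0}\big(U_0\cap U_{x_s}\cap U_{y_{s'}}\cap U_u\big)a_{-\lambda_0}.
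\]
Fix $n'$ and a pair of values $(s,s')$. By (b) and Lemma~\ref{lem:volume}, the set of $n$ that produce these values has $\nu$-measure at most
\[
e^{-2\rho(\lambda_0)}\exp\big(\|u\|-s\|v\|-s'\|v'\|-\|x_s-y_{s'}\|\big).
\]
Combining this with \eqref{eq:pair} and summing over $s$ and $s'$ gives
\begin{equation}\label{eq:second}
\EE Z^2\le e^{-2\rho(\lambda_0)}(b_tb'_t)^2S .
\end{equation}

\emph{Conclusion.} By \eqref{eq:first}, \eqref{eq:second} and the Cauchy--Schwarz inequality,
\[
\PP(Z>0)\ge e^{2\rho(\lambda_0)}\,\PP(H)^2/S .
\]
If $Z>0$, then $no\lr no_u$ for some $n\in U_0\cap U_u$. Here $no\in Uo$ and $no_u\in a_uUo$. Let $J$ be the event that every point of $Uo$ is connected to $o$. It has positive probability because $Uo$ is finite. On $\{Z>0\}\cap J\cap a_uJ$ we have $o\lr o_u$. These three events are increasing, so the theorem holds with $c=\PP(J)^2e^{2\rho(\lambda_0)}$.
\end{proof}

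\subsection*{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:equiv}}
Let
\[
I=\{p\in(0,1]:\tau_p(\lambda)>e^{-\|\lambda\|}\text{ for some }\lambda\in\Lambda\}.
\]
By Lemma~\ref{lem:rate}, $p\notin I$ exactly when $\psi_p\le\rho$. If $p\in I$, then $\inf\tau_p>0$ by Proposition~\ref{prop:lro}, so $m_p=0$ and $\psi_p=2\rho$. Conversely, $\inf\tau_p>0$ clearly implies $p\in I$.

The function $p\mapsto\tau_p(\lambda)$ is nondecreasing, and it is a supremum of polynomials. So $I$ is an interval that is open in $(0,1]$, and it contains $1$. Its infimum is $p_u$ by \eqref{eq:pu}, and $p_u\ge p_c>0$. Hence $I=(p_u,1]$ and $p_u<1$. This proves the assertions about $\psi_p$.

Proposition~\ref{prop:decay}(ii), applied at $p_u$, gives $p_u\le p_{2\to2}$. Proposition~\ref{prop:decay}(iii) gives the reverse inequality. The theorem follows.

For the corollary, suppose first that $p\le p_u$. Then (iii), (iv) and (v) hold, by the theorem and Proposition~\ref{prop:decay}(ii). The number of infinite clusters is almost surely constant. If it were one, Harris' inequality would give $\inf\tau_p>0$, contrary to (iv). So (ii) holds too. If $p>p_u$, the infinite cluster is unique and $\inf\tau_p>0$, so (ii)--(v) all fail. \qed

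\section{Convexity and the growth at the threshold}\label{sec:critical}

The function $\rho-\psi_p=m_p-\|\cdot\|$ is a difference of two seminorms, so there is no formal reason for it to be convex across the walls. In higher rank its positive part is convex nevertheless. This is the counterpart of the Weyl-invariant polytope of \cite[Section 5]{LWW}. To prove it, we let the two chains of Theorem~\ref{thm:chains} converge to a point.

\begin{proposition}\label{prop:convex}
Let $r\ge2$ and $0<p\le1$. Then $f_p=\max(0,m_p-\|\cdot\|)$ is a $W$-invariant seminorm on $\fa$.
\end{proposition}

\begin{proof}
The function $f=f_p$ is continuous, even, positively homogeneous and $W$-invariant. It remains to show that $f(\lambda+\lambda')\le f(\lambda)+f(\lambda')$. Since $r\ge2$, linearly independent pairs of rational vectors are dense in $\fa\times\fa$. So we may assume that $\lambda,\lambda'\in\Lambda$ are linearly independent. After applying an element of $W$ to both, we may also assume that $\lambda$ is dominant.

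Fix $j\ge1$, and put
\[
v=j\lambda,\qquad v'=-j\lambda',\qquad\beta=1-\log\tau(v),\qquad\beta'=1-\log\tau(v').
\]
Let $c$ and $L$ be given by Theorem~\ref{thm:chains}. By linear independence, there is an integer $M_0\ge1$ such that $\|iv-i'v'\|>L$ whenever $i,i'\ge M_0$. For $M>M_0$, take $u=M(v-v')$ and $t=M-M_0$. Then
\[
y_{s'}-x_s=(M-s)v-(M-s')v',
\]
so (a) holds.

To check (b), let $\alpha\in\Sigma^+$. We have $0\le\alpha(x_s)\le\alpha(Mv)$. If $\alpha(v')\ge0$, then $\alpha(y_{s'})\ge\alpha(u)$, and the sequence is unimodal. If $\alpha(v')<0$, then $\alpha(Mv)\le\alpha(y_{s'})\le\alpha(u)$, and the sequence is nondecreasing.

Next, $\PP(H)\ge\tau(y_t-x_t)=\tau(M_0(v-v'))$, which does not depend on $M$. Writing $z^+=\max(0,z)$, we also have
\[
S\le(M+1)^2\exp\Big(M\big[(\beta-\|v\|)^++(\beta'-\|v'\|)^++\|v-v'\|\big]\Big).
\]
Theorem~\ref{thm:chains} therefore gives, as $M\to\infty$,
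\[
m(v-v')\le\|v-v'\|+(\beta-\|v\|)^++(\beta'-\|v'\|)^+ .
\]
Divide by $j$ and let $j\to\infty$. Since $\beta/j\to m(\lambda)$ and $\beta'/j\to m(\lambda')$, we obtain
\[
m(\lambda+\lambda')-\|\lambda+\lambda'\|\le f(\lambda)+f(\lambda').\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Let $p=p_u$. By Theorem~\ref{thm:main} we have $m_p\ge\|\cdot\|$, so $f_p=m_p-\|\cdot\|$. Suppose that this seminorm were a norm. Then $T_p$ would be bounded by Proposition~\ref{prop:decay}(i), and \eqref{eq:open} would give $p_u<p_{2\to2}$. This contradicts Theorem~\ref{thm:main}.

So the kernel of $f_p$ is a nonzero $W$-invariant subspace of $\fa$. It is therefore a sum of some of the $\fa_i$, and $\psi_p=\rho$ on its intersection with $\fa_+$. If $\ell=1$, the kernel is all of $\fa$. If $\cG=\T_d^r$, then $m_p$ is also invariant under permutations of the coordinates, and the same conclusion holds. In both cases $m_p=\|\cdot\|$. The asymptotic formula now follows from Lemma~\ref{lem:rate}, (G1) and \eqref{eq:compare}.
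\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Products of trees}
Let $\cG=\T_{d_1}\times\dots\times\T_{d_r}$ with $r\ge2$. Here $\tau_p(x,y)$ depends only on the distances in the factors, so every connection probability is one of the numbers $\tau_p(\lambda)$. The proof of Theorem~\ref{thm:main} then gives a criterion with no constants:
\[
p\le p_u\quad\Longleftrightarrow\quad\tau_p(x,y)\le\prod_{i=1}^r(d_i-1)^{-\dist(x_i,y_i)/2}\ \text{ for all }x,y .
\]
A violation for a single pair of vertices, which can be detected in a finite subgraph, thus certifies uniqueness. By \eqref{eq:power}, for $p<p_u$ the bound can be raised to the power $\log p/\log p_u>1$.

\subsection{The building of $\mathrm{PGL}_3$}
Let $\cG$ be the $1$-skeleton of the building of $\mathrm{PGL}_3$ over a local field with residue field of order $q$. The group is transitive on vertices, and $\rho(\mu(g))=\dist(o,go)\log q$. Our results give
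\[
\tau_{p_u}(x,y)\le q^{-\dist(x,y)},\qquad\tau_{p_u}(x,y)=q^{-(1+o(1))\dist(x,y)} .
\]
Adjacent vertices have $\tau_p\ge p$, so $p_u\le1/q$. In the other direction, $T_p\le\sum_jp^j\mathsf A^j$ and $\|\mathsf A\|=6q$ \cite{CM94}. Hence
\[
\frac1{6q}\le p_u\le\frac1q,
\]
while the degree of the graph is $2(q^2+q+1)$.

\subsection{Symmetric spaces}
The argument of Section~\ref{sec:lro} also applies in the setting of \cite{LWW}. Let $G$ be a connected real semisimple Lie group with finite center and real rank at least two. Let $X=G/K$ and $o=eK$, and let $\rho$ be the usual half sum of positive roots. Place closed unit balls at the points of a Poisson process of intensity $\kappa>0$ on $X$. Let $\tau_\kappa(x,y)$ be the probability that $x$ and $y$ lie in the same component of their union.

\begin{proposition}
For every $\kappa>0$, either $\tau_\kappa(o,go)\le e^{-\rho(\mu(g))}$ for all $g\in G$, or $\inf_{x,y}\tau_\kappa(x,y)>0$.
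\end{proposition}

\begin{proof}
Let $\Lambda$ be the coweight lattice and $a_\lambda=\exp\lambda$. Let $\Sigma^+$ consist of the positive restricted roots, each multiplied by its multiplicity. Let $N$ be the unipotent group attached to the negative roots, and let $U$ be the exponential of the product of the unit balls in its root spaces. Then (G1) and (G2) hold. So does (G3), because the exponential map carries Lebesgue measure to Haar measure on $N$.

Poisson processes satisfy Harris' inequality \cite[Theorem 20.4]{LP18}, and their restrictions to disjoint sets are independent. Every compact subset of $X$ lies in a single component with positive probability. This gives \eqref{eq:compare}, the existence and properties of the seminorm $m$ in Lemma~\ref{lem:rate}, and $\PP(J)>0$.

In the proof of Theorem~\ref{thm:chains}, take $F$ to be a large compact subset of $X$, and read ``within $F$'' as ``using only balls centered in $F$''. In the proof of Proposition~\ref{prop:lro}, replace the open path from $o$ to $o_u$ by the event that these points are joined within a fixed compact set. Nothing else changes.

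So either $\inf\tau_\kappa>0$, or $m\ge\|\cdot\|$. In the second case $\tau_\kappa(o,go)\le Ce^{-\rho(\mu(g))}$ for all $g$. Apply this to $g=\exp(j\lambda)$ with $\lambda\in\fa_+$. Since $\tau_\kappa(o,\exp(\lambda)o)^j\le\tau_\kappa(o,\exp(j\lambda)o)$, letting $j\to\infty$ removes the constant.
\end{proof}

The first alternative excludes a unique unbounded component. We do not prove here that the second alternative implies uniqueness, since that needs a continuum version of \eqref{eq:pu}.

\begin{thebibliography}{Hut20b}

\bibitem[BS96]{BS96} I.~Benjamini and O.~Schramm, \emph{Percolation beyond $\Z^d$, many questions and a few answers}, Electron. Comm. Probab. 1 (1996).

\bibitem[BT72]{BT72} F.~Bruhat and J.~Tits, \emph{Groupes r\'eductifs sur un corps local I}, Publ. Math. IH\'ES 41 (1972).

\bibitem[CM94]{CM94} D.~Cartwright and W.~M\l otkowski, \emph{Harmonic analysis for groups acting on triangle buildings}, J. Austral. Math. Soc. Ser. A 56 (1994).

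\bibitem[CHH88]{CHH88} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem[FN91]{FN91} A.~Fig\`a-Talamanca and C.~Nebbia, \emph{Harmonic analysis and representation theory for groups acting on homogeneous trees}, Cambridge Univ. Press, 1991.

\bibitem[FMW]{FMW} M.~Fr\k{a}czyk, S.~Mellick and A.~Wilkens, \emph{Poisson--Voronoi tessellations and fixed price in higher rank}, preprint, 2023.

\bibitem[FO]{FO} M.~Fr\k{a}czyk and H.~Oh, \emph{Zariski-dense non-tempered subgroups in higher rank of nearly optimal growth}, preprint, 2024.

\bibitem[GR]{GR} J.~Greb\'ik and K.~Recke, \emph{Poisson--Voronoi percolation in higher rank}, preprint, 2025.

\bibitem[Gri99]{Gri99} G.~Grimmett, \emph{Percolation}, 2nd ed., Springer, 1999.

\bibitem[GN90]{GN90} G.~Grimmett and C.~Newman, \emph{Percolation in $\infty+1$ dimensions}, in Disorder in physical systems, Oxford Univ. Press, 1990.

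\bibitem[HP99]{HP99} O.~H\"aggstr\"om and Y.~Peres, \emph{Monotonicity of uniqueness for percolation on Cayley graphs: all infinite clusters are born simultaneously}, Probab. Theory Related Fields 113 (1999).

\bibitem[Hut19]{Hut19} T.~Hutchcroft, \emph{Percolation on hyperbolic graphs}, Geom. Funct. Anal. 29 (2019).

\bibitem[Hut20a]{Hut20a} T.~Hutchcroft, \emph{Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs}, J. Amer. Math. Soc. 33 (2020).

\bibitem[Hut20b]{Hut20b} T.~Hutchcroft, \emph{The $L^2$ boundedness condition in nonamenable percolation}, Electron. J. Probab. 25 (2020).

\bibitem[HP24]{HP24} T.~Hutchcroft and M.~Pan, \emph{Dimension jump at the uniqueness phase transition for percolation in $T\times\Z^d$}, preprint, 2024.

\bibitem[LS97]{LS97} S.~Lalley and T.~Sellke, \emph{Hyperbolic branching Brownian motion}, Probab. Theory Related Fields 108 (1997).

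\bibitem[LP18]{LP18} G.~Last and M.~Penrose, \emph{Lectures on the Poisson process}, Cambridge Univ. Press, 2018.

\bibitem[LWW]{LWW} C.~Lutsko, T.~Weich and L.~L.~Wolf, \emph{Polyhedral bounds on the joint spectrum and temperedness of locally symmetric spaces}, arXiv:2402.02530.

\bibitem[Lyo90]{Lyo90} R.~Lyons, \emph{Random walks and percolation on trees}, Ann. Probab. 18 (1990).

\bibitem[LS99]{LS99} R.~Lyons and O.~Schramm, \emph{Indistinguishability of percolation clusters}, Ann. Probab. 27 (1999).

\bibitem[Mac71]{Mac71} I.~G.~Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, 1971.

\bibitem[Per00]{Per00} Y.~Peres, \emph{Percolation on nonamenable products at the uniqueness threshold}, Ann. Inst. H. Poincar\'e Probab. Statist. 36 (2000).

\bibitem[Qui02]{Qui02} J.-F.~Quint, \emph{Divergence exponentielle des sous-groupes discrets en rang sup\'erieur}, Comment. Math. Helv. 77 (2002).

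\bibitem[Sch99a]{Sch99a} R.~Schonmann, \emph{Stability of infinite clusters in supercritical percolation}, Probab. Theory Related Fields 113 (1999).

\bibitem[Sch99b]{Sch99b} R.~Schonmann, \emph{Percolation in $\infty+1$ dimensions at the uniqueness threshold}, in Perplexing problems in probability, Birkh\"auser, 1999.

\bibitem[Tan19]{Tan19} P.~Tang, \emph{Heavy Bernoulli-percolation clusters are indistinguishable}, Ann. Probab. 47 (2019).

\bibitem[Wal03]{Wal03} J.-L.~Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).

\end{thebibliography}

\end{document}
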